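\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\title[Generic orbit equivalence]{Finitely approximable equivalence relations\\ and generic orbit equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\F}{\mathbb F}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inv}{^{-1}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}

\begin{document}

\begin{abstract}
For a countable group $\Gamma$, let $A(\Gamma)$ be the Polish space of its measure preserving actions on a standard probability space. We show that $A(\Gamma)$ has a comeagre orbit equivalence class when $\Gamma$ is a free group. In finite rank, this is the class of the translation action on the profinite completion. So Dye's theorem, which fails for every non-amenable group, remains true for generic actions of free groups. The same holds for surface groups, finitely generated virtually free groups and free products of amenable groups. Moreover, generic actions of two such infinite groups are orbit equivalent exactly when the groups have the same cost.
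\end{abstract}

\maketitle

\section{Introduction}

\subsection{Measure preserving actions and orbit equivalence}
Let $(X,\mu)$ be a standard non-atomic probability space. All sets and maps are measurable and null sets are neglected. The group $\Aut(X,\mu)$ is Polish in the weak topology, in which $T_k\to T$ if $\mu(T_kA\triangle TA)\to0$ for every set $A$. For a countable group $\Gamma$, the measure preserving actions of $\Gamma$ on $(X,\mu)$ form a closed subset
$$
A(\Gamma)\subseteq \Aut(X,\mu)^\Gamma .
$$
We write $\gamma^a$ for the transformation by which $\gamma\in\Gamma$ acts under $a\in A(\Gamma)$, and $E_a$ for the orbit equivalence relation of $a$. Two actions, possibly of different groups, are {\em orbit equivalent} if their relations are isomorphic, i.e., if some measure preserving bijection carries the orbits of one to the orbits of the other.

By the theorems of H. Dye \cite{dye} and of D. Ornstein and B. Weiss \cite{ow}, all free ergodic actions of infinite amenable groups are orbit equivalent. This fails badly for other groups. D. Gaboriau and S. Popa \cite{gp} found continuum many orbit inequivalent free ergodic actions of each non-Abelian free group $\F_n$. Their result was extended by A. Ioana \cite{ioana} to groups containing $\F_2$ and by I. Epstein \cite{epstein} to all non-amenable groups. In fact, orbit equivalence of such actions cannot be classified by countable structures \cite{ikt}.

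These theorems rest on specially constructed families of actions and leave the behaviour of a generic action undecided. For the finer relation of conjugacy, M. Foreman and B. Weiss \cite{fw} showed that, when $\Gamma$ is infinite amenable, all classes are meagre and non-classifiability persists on every comeagre set. Now, orbit equivalence classes are analytic and conjugacy invariant, and $A(\Gamma)$ has a dense conjugacy class \cite[Section 10]{book}. So every orbit equivalence class is either meagre or comeagre, and we are led to the following problem.
\begin{quote}
Is every orbit equivalence class in $A(\F_n)$, $n\geq2$, meagre, or does Dye's theorem hold on a comeagre set of actions?
\end{quote}

To the best of our knowledge, the answer was not known for any $n\geq 2$. Two earlier results come closest. L. Bowen \cite{bowen} proved that the orbit equivalence class of every free action of $\F_n$ is dense, which is compatible with both alternatives. A. Berenstein, T. Ibarluc\'ia and C. W. Henson \cite{bih}, building on the work of I. Ben Yaacov, A. Berenstein and J. Melleray \cite{bbm}, proved that a generic action of $\F_n$, for $n$ finite, becomes conjugate to the action on the profinite completion $\widehat\F_n$ after the generators are changed on a set of arbitrarily small measure. Such a change, however, need not preserve the orbits. We shall show that the second alternative holds.

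\subsection{Treeable equivalence relations}\label{background}
By a {\em relation} we mean a measure preserving countable Borel equivalence relation $E$ on a standard non-atomic probability space. General references are \cite{book,km}. The {\em full group} $[E]$ consists of the automorphisms whose graphs lie in $E$, and $[[E]]$ is the set of partial automorphisms with this property. The group $[E]$ is Polish for the bi-invariant metric
$$
d_u(S,T)=\mu\{x\mid Sx\neq Tx\}.
$$
If $E$ is ergodic, any two sets of equal measure are the domain and range of an element of $[[E]]$, and $[E]$ is weakly dense in $\Aut(X,\mu)$.

A relation is {\em hyperfinite} if it is an increasing union of relations with finite classes, and an action $a$ is called hyperfinite if $E_a$ is. Every hyperfinite relation is contained in an ergodic hyperfinite one \cite[Section 5]{book}. By Dye's theorem, every ergodic hyperfinite relation is generated by one ergodic transformation and is isomorphic to the relation $E_0$ of eventual equality on $\{0,1\}^\N$ with the fair coin measure. The maps that act by a permutation of $\{0,1\}^k$ on the first $k$ coordinates and fix the others, $k\in \N$, are $d_u$-dense in $[E_0]$ and weakly dense in the full automorphism group.

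A {\em treeing} of $E$ is an acyclic Borel graph whose components are the $E$-classes, and $E$ is {\em treeable} if it has one. By Gaboriau's theorem \cite{gaboriau}, half the average degree of a treeing depends only on $E$ and equals its {\em cost}. For ergodic $E$, the cost lies in $[1,\infty]$, and it is $1$ if $E$ is hyperfinite. A group $\Gamma$ is {\em strongly treeable} if the relations of all its free actions are treeable. These relations then have a common cost, denoted $\cost(\Gamma)$. For example, $\cost(\F_n)=n$.

Let $I_m$ be the relation with a single class on $m$ points, equipped with the uniform measure. For ergodic $E$ and $t>0$, the {\em amplification} $E^t$ is the restriction of $E\times I_m$, for any $m\geq t$, to a set of measure $t/m$, with the measure renormalised. It is well defined up to isomorphism and $(E^t)^s\cong E^{ts}$. If $E$ is treeable, then so is $E^t$, and by \cite{gaboriau}
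\begin{equation}\label{costformula}
\cost(E^t)-1=\frac{\cost(E)-1}{t}.
\end{equation}

\subsection{Finitely approximable and finitely closed relations}
For maps $f,f'$ from $X$ to a finite set, put $d(f,f')=\mu\{x\mid f(x)\neq f'(x)\}$. Composition is written as juxtaposition. For finite valued maps $f$ and $q$, we measure how far $f$ is from being a function of $q$ by
$$
d(f\,|\,q)=\min_\sigma\, d(f,\sigma q),
$$
where $\sigma$ varies over all maps from the target of $q$ to the target of $f$. Clearly,
\begin{equation}\label{triangle}
d(f\,|\,q)\leq d(f\,|\,p)+d(p\,|\,q)\quad\text{and}\quad d(fT\,|\,qT)=d(f\,|\,q)
\end{equation}
for $T\in \Aut(X,\mu)$. An {\em equipartition} is a map $q\colon X\to Z$ onto a finite set, all of whose fibres have the same measure. A {\em cocycle} from $E$ to a group is a map $c$ on $E$ satisfying $c(x,y)c(y,z)=c(x,z)$.

\begin{defi}\label{main def}
A relation $E$ on $(X,\mu)$ is said to be
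\begin{itemize}
\item {\em finitely approximable} if, for every finite $\Phi\subseteq[E]$, finite valued map $f$ and $\eps>0$, there is an equipartition $q$ such that $d(f\,|\,q)<\eps$ and $d(q\phi\,|\,q)<\eps$ for all $\phi\in\Phi$;
\item {\em finitely closed} if, for every finite $\Phi\subseteq [E]$, finite set $K\neq\emptyset$, cocycle $c\colon E\to\Sym(K)$ and $\eps>0$, there is $r\colon X\to K$ such that, for all $\phi\in\Phi$,
$$
\mu\{x\mid r(\phi x)\neq c(\phi x,x)r(x)\}<\eps .
$$
\end{itemize}
\end{defi}

Thus $E$ is finitely approximable if it is nearly generated by permutations of fine finite partitions, and finitely closed if each of its finite extensions has almost invariant sections. The second condition is a form of the density of coboundaries, which occurs in the study of existentially closed actions by I. Goldbring, B. Seward and R. Tucker-Drob \cite{gstd}.

We also recall a notion of A. S. Kechris \cite{kechris}. A residually finite group $\Gamma$ has {\em property MD} if the actions that factor through finite quotients of $\Gamma$ are dense in $A(\Gamma)$. This property passes to subgroups and holds for finitely generated virtually free groups \cite{kechris}. It holds for surface groups by a theorem of Bowen and Tucker-Drob \cite{btd}.

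\subsection{Results}
Our starting point is C. Rosendal's proof \cite{rosendal} that finitely generated groups with the Ribes--Zalesski\u\i{} property have a generic action on the rational Urysohn space. There, an action is first approximated by one with a finite invariant set. Any two actions that agree on this set are then amalgamated over it, and a local criterion for non-meagre orbits finishes the proof.

We follow the same plan, with finite invariant partitions in place of finite invariant sets. The two conditions of Definition \ref{main def} supply the approximation and the amalgamation. The conjugacy action has to be replaced, however. We use instead a Polish group, built from the normaliser of $[E_0]$, that can change a transformation on a small set without changing the relation generated. This leads to a classification theorem.

\begin{thm}\label{classification}
For every $c\in[1,\infty]$ there is, up to isomorphism, exactly one ergodic treeable relation $\E_c$ of cost $c$ that is finitely approximable and finitely closed. Moreover, $\E_c^t\cong \E_{1+(c-1)/t}$ for all $t>0$.
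\end{thm}

Here $\E_1=E_0$. The relations $\E_c$ turn out to be the generic ones.

\begin{thm}\label{generic}
Let $\Gamma$ be a countably infinite, strongly treeable group whose hyperfinite actions are dense in $A(\Gamma)$. Then a comeagre set of $a\in A(\Gamma)$ are free and satisfy $E_a\cong\E_{\cost(\Gamma)}$.
\end{thm}

This applies to infinite groups that are countable free products of amenable groups, finitely generated virtually free groups or surface groups. In many cases the generic class has a concrete representative.

\begin{thm}\label{profinite}
Let $\Gamma$ be an infinite, finitely generated, strongly treeable group with property MD. Then the relation of the translation action of $\Gamma$ on its profinite completion $\widehat\Gamma$, with Haar measure, is isomorphic to $\E_{\cost(\Gamma)}$.
\end{thm}

In particular, we obtain the solution to the problem stated above.

\begin{cor}\label{free}
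For $1\leq n\leq\infty$, the space $A(\F_n)$ has a comeagre orbit equivalence class. When $n$ is finite, it is the class of the action $\F_n\curvearrowright\widehat\F_n$.
\end{cor}

\section{Existence of a generic orbit}
The criterion that we shall verify is due to Kechris and Rosendal \cite{kr}. A proof is also given in \cite[Section 2]{rosendal}.

\begin{lemma}\label{criterion}
Let a Polish group $H$ act continuously on a Polish space and let $\theta$ be a point of that space. If $V\cdot \theta$ is somewhere dense for every neighbourhood $V$ of $1\in H$, then $H\cdot\theta$ is non-meagre.
\end{lemma}

We next collect some elementary facts about equipartitions. Probability measures $\lambda,\lambda'$ are compared by the distance $\sup_S|\lambda(S)-\lambda'(S)|$, and $\mu_B$ denotes the normalised restriction of $\mu$ to $B$.

\begin{lemma}\label{equi}
Let $q\colon X\to Z$ be an equipartition and $T\in\Aut(X,\mu)$.
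\begin{enumerate}
\item If the distribution of $p\colon X\to Z$ is within $\delta$ of a probability measure $\lambda$ on $Z$, then some $p'\colon X\to Z$ with distribution $\lambda$ satisfies $d(p,p')\leq\delta$.
\item There is $\sigma\in\Sym(Z)$ with $d(qT,\sigma q)\leq 2\,d(qT\,|\,q)$.
\item If $E$ is ergodic and $p\colon X\to Z$ is an equipartition, there is $w\in[E]$ with $qw=p$ and $d_u(w,1)\leq d(p,q)$. Consequently, for any $\sigma\in \Sym(Z)$ there is $w\in[E]$ with $qwT=\sigma q$ and $d_u(w,1)\leq d(qT,\sigma q)$.
\item If $d(1_B\,|\,q)\leq\delta<\mu(B)$, there are $Z_B\subseteq Z$ and an equipartition $q_B\colon B\to Z_B$ of $(B,\mu_B)$ with $\mu_B\{x\mid q_B(x)\neq q(x)\}\leq\delta/\mu(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), move the excess measure from the fibres that are too large to those that are too small.

For (2), pick $\tau\colon Z\to Z$ with $d(qT,\tau q)=d(qT\,|\,q)=\eta$. Since $qT$ is uniformly distributed, $|\tau(Z)|\geq(1-\eta)|Z|$. So some permutation $\sigma$ agrees with $\tau$ on at least $(1-\eta)|Z|$ points, and $d(qT,\sigma q)\leq2\eta$.

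For (3), let $D=\{x\mid p(x)\neq q(x)\}$. For each $z$, the sets $D\cap p\inv(z)$ and $D\cap q\inv(z)$ have the same measure. Let $w$ map the first onto the second by an element of $[[E]]$, and let $w$ be the identity off $D$. The second statement follows by taking $p=\sigma qT\inv$.

For (4), choose $Z_B$ so that $B'=q\inv(Z_B)$ satisfies $\mu(B\triangle B')\leq\delta$. Then $\mu(B')>0$, and $\mu_B$ is within $\delta/\mu(B)$ of $\mu_{B'}$. Under $\mu_{B'}$, the map $q$ is uniformly distributed on $Z_B$. Now apply (1) to the restriction of $q$ to $(B,\mu_B)$.
\end{proof}

For the rest of this section, $X=\{0,1\}^\N$. Let $N$ be the group of all $g\in\Aut(X,\mu)$ that carry $E_0$ onto itself. It contains $[E_0]$ and is a Polish group in a topology having the sets
$$
\{g\in N\mid \mu(gA\triangle A)<\eta\text{ for }A\in\mathcal A,\;\; d_u(g\gamma g\inv,\gamma)<\eta\text{ for }\gamma\in\Phi\}
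$$
as a neighbourhood basis at $1$. Here $\mathcal A$ is a finite family of sets, $\Phi\subseteq[E_0]$ is finite and $\eta>0$. Moreover, $N$ acts continuously on $([E_0],d_u)$ by conjugation. For these facts, see \cite[Section 6]{book}.

Fix a countable set $I$. The semidirect product
$$
H=[E_0]^I\rtimes N
$$
is then a Polish group. It acts continuously on $\Aut(X,\mu)^I$, taken with the product of the weak topologies, by
$$
(u,g)\cdot\theta=\big(u_i\,g\theta_ig\inv\big)_{i\in I}.
$$
Let $E(\theta)$ be the relation generated by $E_0$ and the $\theta_i$. Observe that $g$ is an isomorphism from $E(\theta)$ to $E((u,g)\cdot\theta)$. So {\em tuples in the same $H$-orbit generate isomorphic relations}. Also, every $H$-orbit is dense, because $[E_0]$ is weakly dense in $\Aut(X,\mu)$.

\begin{defi}
A tuple $\theta\in\Aut(X,\mu)^I$ is {\em free over $E_0$} if, for every finite group $L$, cocycle $c_0\colon E_0\to L$ and maps $f_i\colon X\to L$, there is a cocycle $c\colon E(\theta)\to L$ extending $c_0$ such that $c(\theta_ix,x)=f_i(x)$ for all $i\in I$.
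\end{defi}

If $\theta$ is free over $E_0$ and $w_i\in[E_0]$, then $(w_i\theta_i)_{i\in I}$ is also free over $E_0$. Indeed, to obtain $c(w_i\theta_ix,x)=f_i(x)$, one prescribes $c(\theta_ix,x)=c_0(\theta_ix,w_i\theta_ix)f_i(x)$.

By a {\em tower} we mean an identification of $(X,\mu)$ with a product $Z\times Y$ of a finite set $Z$, with the uniform measure, and a probability space $(Y,\nu)$, under which
$$
(z,y)\,E_0\,(z',y')\iff y\,E_Y\,y'
$$
for an ergodic hyperfinite relation $E_Y$ on $Y$. Every equipartition is the first coordinate of a tower, as one sees by identifying all its fibres with one of them by elements of $[[E_0]]$. Note that $\id\times g\in[E_0]$ for $g\in[E_Y]$.

The next lemma is the approximation step.

\begin{lemma}\label{tower}
Suppose $E(\theta)$ is finitely approximable. Let $J\subseteq I$ be finite, $M$ a neighbourhood of $1$ in $N$ and $\eps>0$. Then there are a tower $X=Z\times Y$, with first coordinate $q$, and permutations $\sigma_i\in\Sym(Z)$ such that
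\begin{enumerate}
\item $\id\times g\in M$ for all $g\in[E_Y]$,
\item $d(q\theta_i,\sigma_iq)<\eps$ for all $i\in J$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $M$ is the basic neighbourhood given by $\mathcal A$, $\Phi$ and $\eta$. Consider the tower $X=Z_0\times Y_0$, where $Z_0=\{0,1\}^k$ records the first $k$ coordinates. For $k$ large, each $A\in\mathcal A$ is at distance less than $\eta/2$ from a set $S\times Y_0$, and each $\gamma\in\Phi$ is at $d_u$-distance less than $\eta/2$ from a map $\pi\times\id$ with $\pi\in\Sym(Z_0)$. It follows that $\id\times g\in M$ for all $g\in[E_{Y_0}]$. We shall refine this tower to get (2).

Let $m=|Z_0|$, let $q_0\colon X\to Z_0$ be the projection and fix $z_0\in Z_0$. For $z\in Z_0$, let $\tau_z\in[E_0]$ be the involution that exchanges $z$ and $z_0$ in the first coordinate. Choose $0<\delta<1/m$ with $(8m+4)\delta<\eps$. By finite approximability, there is an equipartition $q_*\colon X\to Z_*$ such that
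$$
d(q_0\,|\,q_*)<\delta,\qquad d(q_*\theta_i\,|\,q_*)<\delta,\qquad d(q_*\tau_z\,|\,q_*)<\delta
$$
for $i\in J$ and $z\in Z_0$. Pick $\rho_z\colon Z_*\to Z_*$ with $d(q_*\tau_z,\rho_zq_*)<\delta$. As $\tau_z$ is an involution, we also have $d(q_*,\rho_zq_*\tau_z)<\delta$.

Define $p(z,y)=(z,q_*(z_0,y))$. Since $q_*(z_0,y)=q_*\tau_z(z,y)$, each of the equalities
$$
q_*(z_0,y)=\rho_zq_*(z,y),\qquad q_*(z,y)=\rho_zq_*(z_0,y)
$$
holds for all $(z,y)$ outside a set of measure $m\delta$. Therefore
$$
d(p\,|\,q_*)\leq(m+1)\delta\quad\text{and}\quad d(q_*\,|\,p)\leq m\delta .
$$
By Lemma \ref{equi}(4), applied to $B=\{z_0\}\times Y_0$, there is an equipartition $q_1$ of $Y_0$ onto some $Z_1\subseteq Z_*$ that agrees with $q_*(z_0,\cdot)$ outside a subset of $Y_0$ of measure $m\delta$. Put $Z=Z_0\times Z_1$ and $q(z,y)=(z,q_1(y))$. Then $q$ is an equipartition and $d(p,q)\leq m\delta$. So, by (\ref{triangle}),
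$$
d(q\theta_i\,|\,q)\leq d(q\,|\,q_*)+d(q_*\theta_i\,|\,q_*)+d(q_*\,|\,q)\leq(4m+2)\delta .
$$
Lemma \ref{equi}(2) now gives the $\sigma_i$. Finally, make $q_1$ the first coordinate of a tower $Y_0=Z_1\times Y$ for $E_{Y_0}$. Then $X=Z\times Y$ is a tower. It satisfies (1), because $\id_{Z_1}\times g\in[E_{Y_0}]$ for $g\in[E_Y]$.
\end{proof}

Fix a tower $X=Z\times Y$ with first coordinate $q$, a finite $J\subseteq I$ and permutations $\sigma_i\in \Sym(Z)$, $i\in J$. We set
$$
\mathcal S=\{\psi\in\Aut(X,\mu)^J\mid q\psi_i=\sigma_iq\text{ for all }i\in J\}.
$$
Every $\psi\in\mathcal S$ can be written as $\psi_i(z,y)=(\sigma_iz,\psi_{i,z}y)$, and this identifies $\mathcal S$ homeomorphically with $\Aut(Y,\nu)^{J\times Z}$. Conjugating $\psi$ by $\id\times g$ amounts to conjugating all the $\psi_{i,z}$ by $g$.

The following lemma is the amalgamation step. It says that, over the common finite factor $Z$, our tuple approximates every other one.

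\begin{lemma}\label{amalgam}
Suppose that $\theta$ is free over $E_0$, that $E(\theta)$ is finitely closed and that $(\theta_i)_{i\in J}\in\mathcal S$. Then the conjugates of $(\theta_i)_{i\in J}$ by the maps $\id\times g$, $g\in[E_Y]$, are dense in $\mathcal S$.
\end{lemma}

\begin{proof}
Identifying $Y$ with $\{0,1\}^\N$ and approximating by permutations of cylinders, we see that every non-empty open subset of $\mathcal S$ contains a set of the form
$$
O=\{\psi\in\mathcal S\mid d(p\psi_{i,z},\pi_{i,z}p)<\eta\text{ for all }(i,z)\in J\times Z\},
$$
where $p\colon Y\to K$ is an equipartition, $\pi_{i,z}\in\Sym(K)$ and $\eta>0$. Here, and below for maps defined on $Y$, the distance $d$ is computed with $\nu$.

Let $S$ be an ergodic transformation generating $E_Y$ and let $\kappa\in\Sym(K)$ be a cycle of length $|K|$. Define a cocycle on $E_0$ by
$$
c_0\big((z',S^ky),(z,y)\big)=\kappa^k .
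$$
By freeness, $c_0$ extends to a cocycle $c$ on $E(\theta)$ with $c(\theta_ix,x)=\pi_{i,q(x)}$ for $i\in J$.

Let $m=|Z|$ and choose $\delta>0$ with $(3+2|K|)m\delta<\eta$. Apply finite closedness, with error $\delta$, to $c$ and to the set $\Phi$ consisting of the $\theta_i$ for $i\in J$, the maps $\pi\times\id$ for $\pi\in\Sym(Z)$, and $\id\times S$. We obtain a map $r\colon X\to K$. The functions $r_z(y)=r(z,y)$ then satisfy
$$
d(r_z,r_{z'})\leq m\delta,\qquad d(r_{\sigma_iz}\theta_{i,z},\pi_{i,z}r_z)\leq m\delta,\qquad d(r_zS,\kappa r_z)\leq m\delta
$$
for all $z,z'\in Z$ and $i\in J$.

Fix $z_0\in Z$. The first two inequalities give $d(r_{z_0}\theta_{i,z},\pi_{i,z}r_{z_0})\leq3m\delta$. By the third, the distribution of $r_{z_0}$ is moved by at most $m\delta$ under $\kappa$, so it is within $|K|m\delta$ of the uniform distribution. By Lemma \ref{equi}(1), there is an equipartition $p'\colon Y\to K$ with $d(p',r_{z_0})\leq|K|m\delta$. Hence
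$$
d(p'\theta_{i,z},\pi_{i,z}p')\leq(3+2|K|)m\delta<\eta .
$$
By Lemma \ref{equi}(3), there is $g\in[E_Y]$ with $pg=p'$. Then $d(pg\theta_{i,z}g\inv,\pi_{i,z}p)<\eta$ for all $(i,z)$. That is, the conjugate of $(\theta_i)_{i\in J}$ by $\id\times g$ lies in $O$.
\end{proof}

\begin{prop}\label{orbit}
Suppose that $\theta\in\Aut(X,\mu)^I$ is free over $E_0$ and that $E(\theta)$ is finitely approximable and finitely closed. Then $H\cdot\theta$ is comeagre in $\Aut(X,\mu)^I$.
\end{prop}

\begin{proof}
A dense non-meagre orbit is comeagre. So, by Lemma \ref{criterion}, it is enough to show that $V\cdot\theta$ is somewhere dense for every set
$$
V=\{(u,g)\in H\mid g\in M\text{ and }d_u(u_i,1)<2\eps\text{ for }i\in J\},
$$
where $J\subseteq I$ is finite, $\eps>0$ and $M$ is a neighbourhood of $1$ in $N$. Take the tower and the permutations $\sigma_i$ given by Lemma \ref{tower}, and let $\mathcal S$ be as above. We claim that $V\cdot\theta$ is dense in the open set
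$$
W=\{\psi\in\Aut(X,\mu)^I\mid d(q\psi_i,\sigma_iq)<\eps\text{ for all }i\in J\},
$$
which contains $\theta$.

By Lemma \ref{equi}(3), for $i\in J$ there are $w_i\in[E_0]$ with $d_u(w_i,1)<\eps$ and $qw_i\theta_i=\sigma_iq$. Put $\theta_i'=w_i\theta_i$ for $i\in J$ and $\theta'_i=\theta_i$ otherwise. Then $\theta'$ is free over $E_0$ and $E(\theta')=E(\theta)$. So Lemma \ref{amalgam} applies to $\theta'$.

Now let $\prod_{i\in I}O_i\subseteq W$ be a non-empty basic open set and pick a point $\psi$ in it. As before, for $i\in J$ there are $v_i\in[E_0]$ with $d_u(v_i,1)<\eps$ and $(v_i\psi_i)_{i\in J}\in\mathcal S$. Thus $\mathcal S\cap\prod_{i\in J}v_iO_i$ is a non-empty relatively open subset of $\mathcal S$. By Lemma \ref{amalgam} and Lemma \ref{tower}(1), there is $g\in M$ such that $g\theta_i'g\inv\in v_iO_i$ for all $i\in J$. For these $i$, set
$$
u_i=v_i\inv\, gw_ig\inv\in[E_0].
$$
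Then $d_u(u_i,1)<2\eps$ and $u_ig\theta_ig\inv=v_i\inv g\theta'_ig\inv\in O_i$. For $i\notin J$, use the weak density of $[E_0]$ to choose $u_i\in[E_0]$ with $u_ig\theta_ig\inv\in O_i$. We have found $(u,g)\in V$ with $(u,g)\cdot\theta\in\prod_iO_i$, which proves the claim.
\end{proof}

\section{Coherence under amplification}
Proposition \ref{orbit} will deal with relations of integer or infinite cost. To reach the other costs, we show that our two conditions are preserved by amplification. We first note that they can be tested on a generating group.

\begin{lemma}\label{generators}
If $E=E_a$ for some $a\in A(\Gamma)$, then in each part of Definition \ref{main def} it suffices to consider finite sets $\Phi\subseteq\{\gamma^a\mid\gamma\in\Gamma\}$.
\end{lemma}

\begin{proof}
Let $\Phi\subseteq[E]$ be finite and $\delta>0$. There are a finite $F\subseteq\Gamma$ and maps $k_\phi\colon X\to F$ such that, for each $\phi\in\Phi$, we have $\phi x=k_\phi(x)^ax$ outside a set of measure $\delta$.

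Suppose $q$ is an equipartition with $d\big((f,(k_\phi)_{\phi\in\Phi})\,|\,q\big)<\delta$ and $d(q\gamma^a\,|\,q)<\delta/|F|$ for $\gamma\in F$. Then $d(f\,|\,q)<\delta$ and $d(q\phi\,|\,q)<3\delta$ for $\phi\in \Phi$. Similarly, if $r$ satisfies the second condition with error $\delta/|F|$ for every $\gamma^a$, $\gamma\in F$, then it does so with error $2\delta$ for every $\phi\in\Phi$.
\end{proof}

\begin{prop}\label{amplify}
Let $E$ be ergodic and $t>0$. If $E$ is finitely approximable, then so is $E^t$. If $E$ is finitely closed, then so is $E^t$.
\end{prop}

\begin{proof}
It is enough to treat products $E\times I_m$ and restrictions $E|_B$.

By the Feldman--Moore theorem \cite{fm}, $E$ is the relation of an action of some countable group $\Gamma$. Then $E\times I_m$ is the relation of the product action of $\Gamma\times\Z/m$ on $X\times\Z/m$, and we use Lemma \ref{generators}. Given a finite valued map $f$ on $X\times\Z/m$, apply finite approximability of $E$ to the map $x\mapsto(f(x,j))_{j\in\Z/m}$. If $q$ is the resulting equipartition, then $(x,j)\mapsto(q(x),j)$ is as required. Given a cocycle $c$ on $E\times I_m$, apply finite closedness of $E$ to its restriction to $X\times\{0\}$. Extend the resulting map $r$ by
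$$
r(x,j)=c\big((x,j),(x,0)\big)r(x,0).
$$
By the cocycle identity, the error of this map at $(\gamma,s)\in\Gamma\times\Z/m$ equals the error of the original map at $\gamma$.

Now let $\mu(B)>0$ and let $\Phi\subseteq[E|_B]$ be finite. Extend each $\phi\in\Phi$ by the identity off $B$. Given a finite valued map $f$ on $B$, extend it by a new constant value off $B$, and take an equipartition $q$ for $\Phi$ and $f$ with error $\delta<\mu(B)$. Then $d(1_B\,|\,q)<\delta$. The equipartition $q_B$ of Lemma \ref{equi}(4) satisfies
$$
d(f\,|\,q_B)\leq2\delta/\mu(B),\qquad d(q_B\phi\,|\,q_B)\leq3\delta/\mu(B),
$$
where distances are computed with $\mu_B$. So $E|_B$ is finitely approximable. Finally, by ergodicity there is $\rho\colon X\to B$ that is the identity on $B$ and has its graph in $E$. A cocycle $c$ on $E|_B$ extends to $E$ by $c(x,y)=c(\rho x,\rho y)$. If $r$ has error less than $\delta$ for the extension, then $r|_B$ has error less than $\delta/\mu(B)$ for $c$.
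\end{proof}

We also need a normal form for treeable relations. It is a version of G. Hjorth's lemma on cost attained \cite{hjorth}, and the edge sliding argument that we recall is that of B. Miller and A. Tserunyan \cite{mt}. It uses the following theorem of Tucker-Drob, for which see \cite{tserunyan}: every locally countable Borel graph whose connectedness relation is measure preserving and ergodic has a Borel subgraph, on the same vertices, whose connectedness relation is ergodic and hyperfinite.

\begin{lemma}\label{normal form}
Let $E$ be an ergodic treeable relation of cost $n\in\{1,2,\ldots,\infty\}$ and let $I$ be a countable set with $|I|=n-1$. Then $E\cong E(\theta)$ for some $\theta\in\Aut(X,\mu)^I$ that is free over $E_0$.
\end{lemma}

\begin{proof}
Let $\mathcal T$ be a treeing of $E$. By the theorems of Tucker-Drob and Dye, we may assume that some subgraph $\mathcal T_0\subseteq\mathcal T$ is a treeing of $E_0$. Choose one orientation for each remaining edge, and write the set of these oriented edges as the disjoint union of the graphs of countably many maps $\phi_k\colon A_k\to B_k$ in $[[E]]$. Since $E_0$ has cost $1$, we have $\sum_k\mu(A_k)=n-1$. After subdividing, we can therefore split the indices into sets $P_i$, $i\in I$, with $\sum_{k\in P_i}\mu(A_k)=1$.

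For each $i$, choose partitions $(A'_k)_{k\in P_i}$ and $(B'_k)_{k\in P_i}$ of $X$ with $\mu(A'_k)=\mu(B'_k)=\mu(A_k)$, and bijections $\alpha_k\colon A'_k\to A_k$ and $\beta_k\colon B_k\to B'_k$ in $[[E_0]]$. Let $\theta_i$ equal $\beta_k\phi_k\alpha_k$ on $A'_k$. Then $\theta_i\in\Aut(X,\mu)$ and $E=E(\theta)$.

As $\mathcal T$ is acyclic, a cocycle on $E$ can be prescribed arbitrarily on its edges. Given $c_0$ and the $f_i$, we use $c_0$ on $\mathcal T_0$ and put
$$
c(\phi_k\alpha_kx,\alpha_kx)=c_0(\phi_k\alpha_kx,\theta_ix)\,f_i(x)\,c_0(x,\alpha_kx)
$$
for $k\in P_i$ and $x\in A'_k$. Then $c$ extends $c_0$ and $c(\theta_ix,x)=f_i(x)$.
\end{proof}

\begin{thm}\label{unique}
Two ergodic treeable relations of the same cost that are both finitely approximable and finitely closed are isomorphic.
\end{thm}

\begin{proof}
Let $E$ and $E'$ be the relations and $c$ their cost. Suppose first that $c\in\{1,2,\infty\}$. By Lemma \ref{normal form}, $E\cong E(\theta)$ and $E'\cong E(\theta')$ for some $\theta,\theta'\in\Aut(X,\mu)^I$ that are free over $E_0$. By Proposition \ref{orbit}, the orbits $H\cdot\theta$ and $H\cdot\theta'$ are both comeagre and hence equal. So $E\cong E'$.

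If $1<c<\infty$, put $t=c-1$. By (\ref{costformula}) and Proposition \ref{amplify}, the case of cost $2$ gives $E^t\cong(E')^t$. Amplifying by $1/t$, we get $E\cong E'$.
\end{proof}

\section{Generic actions}
It remains to see when the two conditions hold generically. For one of them, no assumption on the group is needed. The proof is the usual argument showing that generic objects are existentially closed.

\begin{prop}\label{closed generic}
For every countable group $\Gamma$, the relation $E_a$ is finitely closed for a comeagre set of $a\in A(\Gamma)$.
\end{prop}

\begin{proof}
Consider a set $K=\{1,\ldots,k\}$, a finite $F\subseteq\Gamma$, a rational $\eps>0$ and a map $e=(e_\gamma)_{\gamma\in F}\colon X\to\Sym(K)^F$ taken from a fixed countable $d$-dense set of such maps. Let $O(K,F,e,\eps)$ be the set of $a\in A(\Gamma)$ for which some $r\colon X\to K$ satisfies
$$
\mu\{x\mid r(\gamma^ax)\neq e_\gamma(x)r(x)\}<\eps\quad\text{for all }\gamma\in F.
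$$
These countably many sets are open. So a comeagre set of actions lie on the boundary of none of them. Let $a$ be such an action.

Suppose a cocycle $c\colon E_a\to\Sym(K)$ is given, along with $F$ and $\eps$. Choose $e$ so that, for each $\gamma\in F$, we have $e_\gamma(x)=c(\gamma^ax,x)$ outside a set of measure less than $\eps$. Give $K$ the uniform measure and let $\tilde a$ be the action on $X\times K$ defined by
$$
\gamma^{\tilde a}(x,j)=\big(\gamma^ax,\,c(\gamma^ax,x)j\big).
$$
Let $\mathcal A$ be a finite family of subsets of $X$ and $F'\subseteq\Gamma$ a finite set. There is a measure preserving bijection $\psi\colon X\times K\to X$ such that $\psi(B\times K)=B$ whenever $B$ is a fibre of $e$, a member of $\mathcal A$, or a set $\gamma^aA$ with $\gamma\in F'$ and $A\in\mathcal A$. The action $b=\psi\tilde a\psi\inv$ then satisfies $\gamma^bA=\gamma^aA$ for $\gamma\in F'$ and $A\in\mathcal A$. Moreover, the map $r(\psi(x,j))=j$ shows that $b\in O(K,F,e,\eps)$.

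Since $\mathcal A$ and $F'$ were arbitrary, $a$ lies in the closure of $O(K,F,e,\eps)$, and hence in the set itself. A map $r$ witnessing this has error less than $2\eps$ for $c$ at every $\gamma^a$, $\gamma\in F$. By Lemma \ref{generators}, $E_a$ is finitely closed.
\end{proof}

\begin{prop}\label{approx generic}
If the hyperfinite actions are dense in $A(\Gamma)$, then $E_a$ is finitely approximable for a comeagre set of $a\in A(\Gamma)$.
\end{prop}

\begin{proof}
The relation $E_0$ is finitely approximable, as is shown by the projections onto $\{0,1\}^k$. The property clearly passes to subrelations, so all hyperfinite relations have it. For a finite $F\subseteq\Gamma$, a finite valued map $f$ and $\eps>0$, consider the set of $a$ admitting an equipartition $q$ with $d(f\,|\,q)<\eps$ and $d(q\gamma^a\,|\,q)<\eps$ for all $\gamma\in F$. This set is open and contains all hyperfinite actions, so it is dense. Intersect these sets over all $F$, all rational $\eps$ and a countable dense set of maps $f$ into each $\{1,\ldots,k\}$, and apply Lemma \ref{generators}.
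\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}, given Theorem \ref{classification}]
A generic action of any countably infinite group is free \cite{gk}. A generic action of a group without property (T) is ergodic \cite{gw}. See also \cite[Sections 10 and 12]{book} for these two facts. An infinite group with a treeable free action does not have property (T) \cite{as}. So, for a comeagre set of $a\in A(\Gamma)$, the action $a$ is free and $E_a$ is ergodic and treeable of cost $\cost(\Gamma)$. By Propositions \ref{closed generic} and \ref{approx generic}, it is also finitely closed and finitely approximable. Theorem \ref{classification} identifies it as $\E_{\cost(\Gamma)}$.
\end{proof}

Note that Theorem \ref{classification} was used only in the last sentence, to name the relation. We now verify the hypotheses of Theorem \ref{generic} for a number of groups.

\begin{lemma}\label{examples}
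The class of countable groups $\Gamma$ whose hyperfinite actions are dense in $A(\Gamma)$ contains all amenable groups and all groups with property MD, and is closed under countable free products.
\end{lemma}

\begin{proof}
All actions of amenable groups are hyperfinite \cite{ow}, and so are actions that factor through finite groups.

Suppose $\Gamma$ is the free product of groups $\Gamma_j$ in the class, so that $A(\Gamma)=\prod_jA(\Gamma_j)$, and let $U_j\subseteq A(\Gamma_j)$ be non-empty and open. Pick hyperfinite actions $a_j\in U_j$. There are $S_j\in\Aut(X,\mu)$ carrying $E_{a_j}$ into $E_0$. By the weak density of $[E_0]$, there are $w_j\in[E_0]$ with $w_jS_j$ so close to the identity that the conjugate $b_j$ of $a_j$ by $w_jS_j$ still lies in $U_j$. The action $b=(b_j)$ of $\Gamma$ satisfies $E_b\subseteq E_0$ and is therefore hyperfinite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classification}]
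Uniqueness is Theorem \ref{unique}. By Lemma \ref{examples}, the groups $\Z$, $\F_2$ and $\F_\infty$ satisfy the hypotheses of Theorem \ref{generic}. As we just saw, their generic actions give ergodic treeable relations of cost $1$, $2$ and $\infty$ that are finitely approximable and finitely closed. By (\ref{costformula}) and Proposition \ref{amplify}, the amplifications of the relation of cost $2$ provide examples of every cost in $(1,\infty)$. The formula for $\E_c^t$ follows from the same two facts and uniqueness.
\end{proof}

\section{More on generic actions}
We now turn to profinite completions. Here the almost invariant sections are obtained from finite actions of a subgroup of finite index.

\begin{proof}[Proof of Theorem \ref{profinite}]
Let $\mu$ be the Haar measure on $\widehat\Gamma$. The translation action is free and ergodic, so its relation $E$ is treeable of cost $\cost(\Gamma)$. The quotient maps $\widehat\Gamma\to\Gamma/\Lambda$, for $\Lambda$ normal of finite index, are equivariant equipartitions that generate the measure algebra. So $E$ is finitely approximable by Lemma \ref{generators}. By Theorem \ref{classification}, we need only show that $E$ is finitely closed.

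Let $c\colon E\to\Sym(K)$ be a cocycle, $F\subseteq\Gamma$ a finite set and $\eps>0$. Write $c_\gamma(x)=c(\gamma x,x)$. There are a normal subgroup $\Lambda\leq\Gamma$ of finite index $m$ and maps $e_\gamma\colon\widehat\Gamma\to\Sym(K)$, constant on the cosets of the closure $\overline\Lambda$, such that
$$
\sum_{\gamma\in F}d(c_\gamma,e_\gamma)<\eps .
$$
Choose coset representatives $t_1,\ldots,t_m$ for $\Lambda$ in $\Gamma$, and write $\gamma t_j=t_{\gamma\cdot j}\lambda_{\gamma,j}$ with $\lambda_{\gamma,j}\in\Lambda$. For a measure preserving action of $\Lambda$ on a probability space $(Y,\nu)$ and a map $R=(R_1,\ldots,R_m)\colon Y\to K^m$, put
$$
\err(R)=\frac1m\sum_{\gamma\in F}\sum_{j=1}^m\nu\big\{y\;\big|\; R_{\gamma\cdot j}(\lambda_{\gamma,j}y)\neq e_\gamma(t_j)R_j(y)\big\}.
$$

Consider first the action $\lambda(x,k)=(\lambda x,c_\lambda(x)k)$ on $Y=\overline\Lambda\times K$, with $R_j(x,k)=c_{t_j}(x)k$. The cocycle identity gives
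$$
R_{\gamma\cdot j}\big(\lambda_{\gamma,j}(x,k)\big)=c_{\gamma t_j}(x)k=c_\gamma(t_jx)R_j(x,k),
$$
and so $\err(R)<\eps$. For fixed $R$, the number $\err(R)$ depends continuously on the action. Since $\Lambda$ has property MD, we still have $\err(R)<\eps$ for some action on $Y$ that factors through a finite quotient of $\Lambda$. For that action, $\err(R)$ is the average of the corresponding quantities over the orbits. Hence there is a finite transitive $\Lambda$-set carrying a map $R$ with $\err(R)<\eps$.

This finite action is a factor of the action of $\Lambda$ on $\overline\Lambda=\widehat\Lambda$. Lift $R$ to $\overline\Lambda$ and define $r(t_jx)=R_j(x)$ for $x\in\overline\Lambda$. Then
$$
\sum_{\gamma\in F}\mu\{x\mid r(\gamma x)\neq e_\gamma(x)r(x)\}=\err(R)<\eps .
$$
Thus $r$ has error less than $2\eps$ for $c$ at every $\gamma\in F$, and Lemma \ref{generators} finishes the proof.
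\end{proof}

Corollary \ref{free} follows from Theorems \ref{generic} and \ref{profinite} and Lemma \ref{examples}.

Amenable groups are strongly treeable, and the class of strongly treeable groups is closed under countable free products \cite{gaboriau}. It also contains the finitely generated virtually free groups \cite{jkl} and, by a theorem of C. Conley, D. Gaboriau, A. Marks and R. Tucker-Drob \cite{cgmt}, the surface groups. So, by Lemma \ref{examples}, Theorem \ref{generic} applies to every infinite group that is a countable free product of groups of these three kinds. For generic actions of such groups, the invariance of cost has a converse.

\begin{cor}
Let $\Gamma$ and $\Delta$ satisfy the hypotheses of Theorem \ref{generic}. Then generic actions of $\Gamma$ and $\Delta$ are orbit equivalent if and only if $\cost(\Gamma)=\cost(\Delta)$.
\end{cor}

For instance, generic actions of $\F_2$, of $\Z^2*\Z^2$ and of the free product of four groups of order two are all orbit equivalent. Also, the fundamental group $\Gamma_g$ of the closed orientable surface of genus $g\geq2$ has cost $2g-1$ \cite{gaboriau}. So Theorem \ref{profinite} gives a statement in which genericity plays no role.

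\begin{cor}
For $g\geq2$, the actions $\Gamma_g\curvearrowright\widehat\Gamma_g$ and $\F_{2g-1}\curvearrowright\widehat\F_{2g-1}$ are orbit equivalent.
\end{cor}

The crossed product von Neumann algebra of a free action depends only on its relation \cite{fm}. Together with the formula $\E_\infty^t\cong\E_\infty$, this gives one more consequence.

\begin{cor}
For every $n\leq\infty$, there is a single ${\rm II}_1$ factor that is isomorphic to $L^\infty(X,\mu)\rtimes_a\F_n$ for a comeagre set of $a\in A(\F_n)$. For a generic action of $\F_\infty$, both the relation and the factor are isomorphic to all their amplifications.
\end{cor}

Finite closedness cannot be omitted from Theorem \ref{classification}. Indeed, Ioana \cite{ioana2} gave uncountably many orbit inequivalent free ergodic profinite actions of $\F_2$, and the relations of all of these are treeable, finitely approximable and of cost $2$. On the other hand, we do not know whether the density of hyperfinite actions is needed in Theorem \ref{generic}. Nor do our methods decide whether a non-treeable group such as $\F_2\times\F_2$ has a comeagre orbit equivalence class, since Lemma \ref{amalgam} depends on being able to prescribe cocycles freely.

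\end{document}
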